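\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\schrom}{\chi_{\mathrm s}}
\newcommand{\Lap}{\mathcal L}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\gap}{gap}

\title[The strong colouring conjecture for almost every degree]{The strong colouring conjecture holds\\ for almost every maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The strong colouring conjecture asserts that if the vertices of a graph of maximum degree~$\Delta$ are split into classes of size~$2\Delta$, then they can also be split into $2\Delta$ independent transversals of these classes.
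We prove this exact bound, for graphs of any order, for all $\Delta$ outside a set of density zero.
More precisely, we prove it for every large $\Delta$ such that some prime lies at most about $\Delta^{0.06}$ below $2\Delta$.
Under Cram\'er's conjecture on prime gaps, this covers all large~$\Delta$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a graph and $r$ a positive integer. Add fewer than $r$ isolated vertices to $G$ so that its order is divisible by $r$.
Then $G$ is \emph{strongly $r$-colourable} if, for every partition of the vertices into classes of size $r$, some proper $r$-colouring uses every colour in every class.
The least such $r$ is the \emph{strong chromatic number} $\schrom(G)$, first studied by Alon~\cite{Alon88} and Fellows~\cite{Fellows}.

Alon~\cite{Alon92} showed that $\schrom(G)=O(\Delta(G))$. Haxell obtained the bounds $3\Delta(G)-1$~\cite{Haxell04} and $(11/4+o(1))\Delta(G)$~\cite{Haxell08}.
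The central problem of the area is the following conjecture (see~\cite{ABZ}), which would be tight for $K_{\Delta,\Delta}$.

\begin{conjecture}\label{conj}
Every graph $G$ with at least one edge satisfies $\schrom(G)\le 2\Delta(G)$.
\end{conjecture}

Aharoni, Berger and Ziv~\cite{ABZ} proved its fractional relaxation.
For graphs on $n$ vertices, the conjecture holds when $\Delta(G)\ge n/6$~\cite{AM,JJM}, and Lo and Sanhueza-Matamala~\cite{LS} proved it asymptotically when $\Delta(G)\ge cn$ for a fixed $c>0$.
Recently Zhang~\cite{Zhang} showed that classes of size $(1+o(1))\Delta$ suffice if no vertex has more than $o(\Delta)$ neighbours in any one class.

We prove Conjecture~\ref{conj} exactly, with no assumption on the graph, for almost every value of the maximum degree.
Call $\Delta$ \emph{admissible} if there is a prime $p$ with $1\le 2\Delta+1-p\le\Delta^{0.06}$.

\begin{theorem}\label{thm:strong}
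There exists $\Delta_0$ such that $\schrom(G)\le 2\Delta(G)$ for every graph $G$ whose maximum degree is admissible and at least $\Delta_0$.
In particular, for every fixed $B$, Conjecture~\ref{conj} holds for all but $O(x/\log^B x)$ values $\Delta\le x$ of the maximum degree.
\end{theorem}

The second sentence follows from the first by a theorem of Jia~\cite{Jia}: for fixed $\varepsilon,B>0$, the interval $[n,n+n^{1/20+\varepsilon}]$ contains a prime for all but $O(x/\log^Bx)$ integers $n\in[x,2x]$.
Cram\'er's conjecture implies that every large $\Delta$ is admissible.
We do not settle Conjecture~\ref{conj} for small or inadmissible $\Delta$.

An \emph{independent transversal} of a partition $\mathcal P=\{V_1,\dots,V_k\}$ of $V(G)$ is an independent set with exactly one vertex in each class.
Theorem~\ref{thm:strong} amounts to the following statement.

\begin{theorem}\label{thm:main}
Let $\Delta$ be admissible and sufficiently large. If $\Delta(G)\le\Delta$ and $\mathcal P$ is a partition of $V(G)$ into classes of size $2\Delta$, then $V(G)$ can be partitioned into independent transversals of~$\mathcal P$.
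\end{theorem}

Taking complements gives a tiling result with no error term and no restriction on the number of classes.

\begin{corollary}
For almost every even $n$ and every $k\ge2$, each $k$-partite graph with classes of size $n$ and minimum degree at least $(k-3/2)n$ has a perfect $K_k$-tiling.
\end{corollary}

The proof is topological. We work with $2\Delta+1=p+m$ colours, of which $p$ are permuted by $\ZZ_p$ and $m$ are fixed.
Section~\ref{sec:partial} gives tools for bounding the connectivity of a complex of partial list colourings.
Section~\ref{sec:few} finds $m$ disjoint independent transversals, which serve the fixed colours.
The main work is in Sections~\ref{sec:clusters} and~\ref{sec:key}. There we show that, after a small modification of the graph, deleting a fixed colour from a class lowers the connectivity by at most one.
In Section~\ref{sec:main} a Borsuk--Ulam argument then produces the colouring.

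Complexes of partial colourings come from work on Tverberg's theorem with constraints~\cite{Engstrom,BMZ}; see also the recent paper~\cite{BB}.
Our last step combines Dold's argument~\cite{Dold} with the proof of the topological Hall theorem~\cite{AH,Meshulam}.

Throughout, $\gamma>0$ is a sufficiently small constant, $\Delta$ is large in terms of $\gamma$, and from now on the constants in $O(\cdot)$ are absolute.
We fix the prime $p$ and put $m=2\Delta+1-p$ and $M=\Delta^{0.06}$, so $1\le m\le M$.
We may assume that $G$ is $\Delta$-regular: repeatedly take two copies of $(G,\mathcal P)$ and join the two copies of each vertex of degree less than $\Delta$.

We write $d_Z(x)=|N_G(x)\cap Z|$, and $\partial Z$ for the number of edges of $G$ leaving $Z$.
For a graph $H$, let $A_H$ be its adjacency matrix, let $\Lap_H(f)=\sum_{xy\in E(H)}(f_x-f_y)^2$, and let $\gap(H)$ be the second smallest eigenvalue of this form.
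Finally, $\|\cdot\|$ is the Euclidean norm and $t^+=\max\{t,0\}$.

\section{Partial colourings}\label{sec:partial}

For a graph $\Gamma$, let $C(\Gamma)$ be the augmented chain complex over $\FF_p$ of its independence complex, indexed so that $C_j$ is spanned by the independent $j$-sets.
Let $\eta(\Gamma)$ be the least $j$ with $H_j(C(\Gamma))\neq0$, or $\infty$ if there is none. If $\Gamma$ has an isolated vertex, then $\eta(\Gamma)=\infty$.
For a vertex $x$ and an edge $xy$, standard exact sequences (see~\cite{Meshulam}) give
\begin{align}
\eta(\Gamma)&\ge\min\{\eta(\Gamma-x),\ 1+\eta(\Gamma-x-N(x))\},\label{eq:vertex}\\
\eta(\Gamma)&\ge\min\{\eta(\Gamma-xy),\ 1+\eta(\Gamma-N(x)-N(y))\}.\label{eq:edge}
\end{align}

A \emph{position} is a graph $H$ with a list assignment $L$.
Its partial proper $L$-colourings are the independent sets of the graph on $\{(v,c):c\in L(v)\}$ in which two pairs are adjacent if they have the same vertex, or the same colour and adjacent vertices.
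This defines $C(H,L)$ and $\eta(H,L)$. We put
\[h(H,L)=|V(H)|-\eta(H,L).\]

To \emph{colour $v$ with $c$} is to delete $v$ from $H$ and $c$ from the lists of its neighbours. To \emph{discard} $v$ is just to delete it.
We bound $h$ by a game in which we choose moves and an adversary chooses their outcomes. The \emph{cost} of an outcome is $0$ unless stated.
\begin{itemize}
\item \emph{Offer $c\in L(v)$ to $v$.} Either $v$ \emph{accepts} and is coloured with $c$, or it \emph{rejects} and $c$ is deleted from $L(v)$.
\item \emph{Force $v$}, allowed if some colour of $L(v)$ is in no neighbour's list. Then $v$ is coloured with some colour.
\item \emph{Remove $v$.} Either $v$ is coloured, or it is discarded at cost $1$.
\item \emph{Explode an edge $uv$.} Either the edge is deleted, or, at cost $1$, both $u$ and $v$ are deleted and a single colour is deleted from the lists of their neighbours.
\item \emph{Clear a vertex set $W$} using a set of $|W|+1$ colours. A non-empty subset $T$ of these colours is deleted from the lists of $W$, at cost $1-|T|$.
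\end{itemize}
For each move, $h$ is at most the maximum over the outcomes of the cost plus the new value of $h$.
For the first three moves this follows from~\eqref{eq:vertex}, and for the fourth from~\eqref{eq:edge}.
For the last, every partial colouring misses one of the given colours on $W$, and we apply the Mayer--Vietoris spectral sequence to the resulting cover.

The game will end with the following lemma.

\begin{lemma}\label{lem:spectral}
If the matrix $\operatorname{diag}(|L(v)|-d_H(v))-A_H$ is positive definite, then $h(H,L)\le0$.
\end{lemma}

Eigenvalue criteria of this kind are familiar in characteristic zero~\cite{ABM}, but we need characteristic~$p$.
The use of a Lefschetz theorem was suggested by the work of Adiprasito and Bj\"orner~\cite{AB} on filtered geometric lattices.

\begin{theorem}[Goresky and MacPherson {\cite[Part II, \S1.2]{GM}}]\label{thm:GM}
Let $U$ be a connected non-singular complex variety of dimension $s$, and let $U\to\mathbb{CP}^N$ be an algebraic map with finite fibres, not necessarily proper.
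Let $U_\varepsilon$ be the preimage of the $\varepsilon$-neighbourhood of a given hyperplane.
If $\varepsilon$ is small enough, then the pair $(U,U_\varepsilon)$ is $(s-1)$-connected.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:spectral}]
Let $V=V(H)$ and $n=|V|$, and identify the colours with a finite set $\mathcal C$ of integers.
By the Perron--Frobenius theorem and rational approximation, there are positive integers $b_v$ with
\begin{equation}\label{eq:b}
|L(v)|\,b_v>\sum_{u\in N_H(v)}(b_u+b_v)\qquad\text{for all }v\in V.
\end{equation}

Take $S\subseteq V$ and, for $v\in S$, a set $P_v\subseteq\CC\setminus\mathcal C$ with $|P_v|\le|N_H(v)\setminus S|$.
For $x\in\CC^S$, let $Z_v(x)$ be the multiset consisting of $P_v$ and the points $x_u$ with $u\in N_H(v)\cap S$.
Let $U$ be the set of $x$ with $x_v\notin Z_v(x)$ for all $v$, and let $D_U$ be the set of $x\in U$ with $x_v\in L(v)$ for some $v$. We first show that
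\begin{equation}\label{eq:fibre}
H_i(U,D_U)=0\qquad\text{for }i<|S|.
\end{equation}
Define
\[\psi(x)=\prod_{v\in S}\Bigg(\frac{\prod_{c\in L(v)}(x_v-c)}{\prod_{z\in Z_v(x)}(x_v-z)}\Bigg)^{b_v}.\]
Apply Theorem~\ref{thm:GM} to $x\mapsto[\psi(x):1:x]$ and the first coordinate hyperplane.
It gives $H_i(U,U')=0$ for $i<|S|$, where $U'=\{x\in U:|\psi(x)|<\varepsilon\|(1,x)\|\}\supseteq D_U$ and $\varepsilon$ is small.

Let $r_v=\min\{1/2,\operatorname{dist}(x_v,Z_v(x))\}$, and suppose that $\operatorname{dist}(x_v,L(v))\ge r_v/10$ for all $v\in S$.
Up to factors independent of $x$, the numerator for $v$ is at least $r_v(1+|x_v|)^{|L(v)|}$ in absolute value. The denominator is at most $r_v(1+|x_v|)^{d_H(v)}\prod_{u\in N_H(v)\cap S}(1+|x_u|)$.
By~\eqref{eq:b}, $|\psi(x)|$ is at least a constant times $\prod_v(1+|x_v|)$, so $x\notin U'$ if $\varepsilon$ is small.

Now, whenever $|x_v-c|\le r_v/5$ for some $c\in L(v)$, move $x_v$ a fraction $\min\{1,2-10|x_v-c|/r_v\}$ of the way to $c$.
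This is a homotopy within $U$ that preserves $D_U$ and carries $U'$ into $D_U$.
So the identity of $H_i(U,D_U)$ factors through $H_i(U,U')$, proving~\eqref{eq:fibre}.

Let $Y$ be the set of $x\in\CC^V$ such that no edge $uv$ has $x_u=x_v\in\mathcal C$, and let $D$ be the set of $x\in Y$ with $x_v\in L(v)$ for some $v$.
For $x\in Y$, let $S$ be the set of vertices whose coordinate differs from those of all their neighbours. Partition $V\setminus S$ into blocks of equal coordinate, and stratify $Y$ by these data.
Every block has at least two vertices, so a stratum is an open subset of a linear subspace of real codimension at least $n-|S|$.

A stratum, paired with its intersection with $D$, fibres over the space of coordinates of the blocks, with fibres of the form $(U,D_U)$. Local triviality comes from isotopies of $\CC$ fixing $\mathcal C$.
By~\eqref{eq:fibre} and the Serre spectral sequence, this pair has no homology below degree $|S|$.
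Near the stratum, $D$ is defined by the coordinates in $S$ alone, so the Thom isomorphism applies relative to $D$.
Adding the strata in order of codimension, we obtain $H_i(Y,D)=0$ for $i<n$.

Finally, let $X$ be the geometric complex of partial colourings.
A point of $X$ is a non-empty partial colouring $(c_v)$ with weights $t_v$, which we scale so that $\max t_v=1$; uncoloured vertices have weight $0$.
Setting $x_v=t_vc_v+(1-t_v)\sqrt{-1}$ defines a map $X\to D$. It is null-homotopic in $Y$, by shrinking the weights.
Conversely, given $x\in D$ and $c\in L(v)$, give $(v,c)$ the weight
\[\Big(\min\big(\{\varepsilon\}\cup\{|x_u-c|:u\in N_H(v)\}\big)-|x_v-c|\Big)^+.\]
For small $\varepsilon$ this defines a map $D\to X$, and the composite $X\to X$ sends each face into itself.
Hence $\tilde H_{i-1}(X)$ embeds in the kernel of $\tilde H_{i-1}(D)\to\tilde H_{i-1}(Y)$, which is zero for $i<n$.
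\end{proof}

We will need to adjust the matrix in Lemma~\ref{lem:spectral}. Given a graph $H$ and $\sigma:V(H)\to\mathbb R$, put $\rho=d_H-\sigma$ and
\[E(f)=2\sum_{xy\in E(H)}f_xf_y-\sum_x\sigma_xf_x^2=\sum_x\rho_xf_x^2-\Lap_H(f).\]
A \emph{subsolution} is a function $g:V(H)\to[0,1]$ with $\sigma_xg_x\le(A_Hg)_x$ for all $x$.
By Perron--Frobenius, $E$ is negative definite if and only if $0$ is the only subsolution.

A remove move updates $(H,\sigma)$ as follows: the vertex is deleted and, if it was discarded, $\sigma$ increases by $1$ at its neighbours in $H$.
We call $(H,\sigma)$ a \emph{model} of a position on the same vertex set if, after any sequence of remove moves, negative definiteness of $E$ implies $h\le0$.
By Lemma~\ref{lem:spectral}, $(H,|L|-d_H)$ is a model of $(H,L)$, and it has $\rho=2d_H-|L|$.

\begin{lemma}\label{lem:model}
The following operations turn a model into a model.
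\begin{enumerate}[(i)]
\item \emph{Cutting} an edge $xy$ with parameter $\theta>0$: delete it, and decrease $\sigma_x$ by $\theta$ and $\sigma_y$ by $1/\theta$.
\item \emph{Spreading} a function $\lambda\ge0$: replace $\sigma$ by $\sigma+\lambda-1.01A_H\lambda/\Delta$. Here we require $\Delta(H)\le\Delta$, and $\sigma_y\ge0.999\Delta$ whenever $\lambda_y>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cutting cannot decrease $E$, since $2f_xf_y\le\theta f_x^2+f_y^2/\theta$.
For (ii), a subsolution $g$ of the old model satisfies $g_y^2\le1.01(A_Hg^2)_y/\Delta$ whenever $\lambda_y>0$, by Cauchy--Schwarz. So the new form is non-negative at $g$.
Both arguments remain valid after remove moves.
\end{proof}

\section{Disjoint independent transversals}\label{sec:few}

This section provides the transversals for the fixed colours.

\begin{lemma}\label{lem:short}
If $L(v)\subseteq[m]$ for all $v$, then $\eta(G,L)\ge\sum_v|L(v)|/(2\Delta)$.
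\end{lemma}

\begin{proof}
We prove a more general statement. Let $H_1,\dots,H_m$ be subgraphs of $G$.
Let $\Gamma$ be their disjoint union, with any two copies of the same vertex of $G$ joined.
For each $x$, let $j_x\ge0$ be an integer that is at most twice the number of graphs $H_c$ not containing $x$, and at most the number of $G$-neighbours of $x$ lying in no $H_c$.
For $x\in V(H_c)$ put
\[e_c(x)=\Delta-j_x-d_{H_c}(x)\ge0,\qquad w_c(x)=1+\frac{j_x+e_c(x)/10}{\Delta}.\]
Let $W$ be the sum of all the weights $w_c(x)$, plus a bonus of $\Delta/2$ if some $H_c$ has a vertex of degree at most $\Delta/10$.
We show by induction on the size of $\Gamma$ that $\eta(\Gamma)\ge W/(2\Delta)$. The lemma is the case $j=0$.

Suppose that $x$ is isolated in some $H_c$, and apply~\eqref{eq:vertex} to the other copies of $x$ in turn.
Each resulting term gains $1$ and deletes at most $\Delta+m$ vertices, so $W$ falls by at most $2\Delta$.
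We may therefore assume that there is no such $x$.

Deleting an edge of $H_c$ does not decrease $W$. By~\eqref{eq:edge}, it suffices to find a \emph{good} edge of some $H_c$: one such that deleting the $\Gamma$-neighbourhoods of its ends decreases $W$ by at most $2\Delta$.
Let $e^*=\max e_c(x)$. If $e^*\ge10m$, take an edge at a vertex attaining the maximum. The deleted weight is at most
\[(2\Delta-e^*+2m)\Big(1+\frac{2m+e^*/10}{\Delta}\Big)\le2\Delta-0.8e^*+6m.\]
If the bonus is present, then $e^*\ge0.9\Delta-2m$. So this edge is good.

We may now assume that all degrees are at least $\Delta-12m$.
For an edge $uv$ of $H_c$, let $D_{uv}=N_{H_c}(u)\cup N_{H_c}(v)$. When we use this edge, we increase each $j_x$ by $|N_{H_c}(x)\cap\{u,v\}|$.
If $u\in V(H_{c'})$ with $c'\ne c$, then $u$ has $\Delta-O(m)$ neighbours common to $H_c$ and $H_{c'}$, and each gains $1/\Delta$ in $w_{c'}$. The same holds for $v$.
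So the other colours lose only $O(m^2/\Delta)=o(1)$ in total.

Hence $W$ falls by at most $w_c(D_{uv})-b/(10\Delta)+o(1)$, where $b$ counts the edges of $H_c$ leaving $D_{uv}$.
Since $w_c(D_{uv})\le|D_{uv}|+O(m)$, the edge is also good if $|D_{uv}|\le1.99\Delta$ or if using it creates the bonus.

Consider a component of $H_c$ with no good edge, and write $N$ and $d$ for its neighbourhoods and degrees. We have
\[w_c(N(z))\le\Delta+\frac1\Delta\sum_{x\in N(z)}(\Delta-d(x))-(\Delta-d(z)).\]
Averaging with weights $d(z)$ gives an edge $uv$ with $w_c(N(u))+w_c(N(v))\le2\Delta$.
As $uv$ is not good, it lies in no triangle, and fewer than $\Delta/100$ edges leave $D=D_{uv}$.

If an edge $xy$ inside $D$ had $D\not\subseteq D_{xy}$, then either $|D_{xy}|\le1.99\Delta$, or a vertex of $D$ would survive with degree at most $0.03\Delta$.
Thus $H_c[D]$ is complete multipartite, and hence complete bipartite.
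An edge $xz$ leaving $D$ at $x$ would create the bonus on the side of $x$.
So the component is $H_c[D]$, and its weight is at most $2\Delta$.

It remains to treat the case in which every component of every $H_c$ has this form.
Two components that share a vertex of $G$ share at least $2\Delta-48m$ vertices. So the components fall into vertex-disjoint groups of at most $m$ each.
Take a vertex of some $H_c$, apply~\eqref{eq:edge} to its edges in $H_c$, and use~\eqref{eq:vertex} as above if it becomes isolated.
Each resulting term gains $1$, deletes the copies of at most two vertices of $G$, and deletes further vertices from only one component.
In a group of $s$ components we can do this $s$ times. So $\eta(\Gamma)$ is at least the number of components, which is at least $W/(2\Delta)$.
\end{proof}

\begin{corollary}\label{cor:few}
The partition $\mathcal P$ has $m$ disjoint independent transversals.
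\end{corollary}

\begin{proof}
We follow the usual proof of the topological Hall theorem.
For $T\subseteq[k]\times[m]$, give each $v\in V_i$ the list $L^T(v)=\{c:(i,c)\in T\}$. By Lemma~\ref{lem:short}, $\eta(G,L^T)\ge|T|$.
So, by induction on $|T|$, there is a chain map from the simplex on $[k]\times[m]$ that fixes the empty face and sends each face $T$ into $C(G,L^T)$.
Its composite with the projection $(v,c)\mapsto(i,c)$ sends each face to a multiple of itself, and hence is the identity.
Thus some partial colouring projects onto $[k]\times[m]$.
\end{proof}

We fix such transversals. Let $S$ be their union, and let $\varphi$ be the corresponding colouring of $S$ with colours in $[m]$.

\section{Clusters}\label{sec:clusters}

Small sets with few outgoing edges will need separate treatment. To describe them we use three facts about eigenvalues.
Fiedler~\cite{Fiedler} proved that deleting a vertex decreases $\gap(H)$ by at most $1$, and that $\gap(H)\ge2\delta(H)-|V(H)|$, where $\delta(H)$ is the minimum degree.
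The third fact is the following.

\begin{lemma}\label{lem:cheeger}
Suppose that $H$ has at most $3\Delta$ vertices and all its degrees lie in $[\Delta/2,\Delta]$.
Then $V(H)$ has a partition into non-empty sets $Y_1,Y_2$ with $e(Y_1,Y_2)=O(\gap(H)\min_i|Y_i|)$.
\end{lemma}

\begin{proof}
Kwok, Lau, Lee, Oveis Gharan and Trevisan~\cite{KLLOT} proved that every graph has conductance $O(j\lambda_2/\sqrt{\lambda_j})$ for each $j\ge2$, where $\lambda_1\le\lambda_2\le\dotsb$ are the eigenvalues of its normalised Laplacian.
Here $\lambda_2\le2\gap(H)/\Delta$. Also $\sum_j(1-\lambda_j)^2\le6$, so $\lambda_{25}\ge1/2$.
\end{proof}

A \emph{candidate} is a set $K$ with $\Delta/2\le|K|\le2.2\Delta$ such that $d_K(x)\ge0.6\Delta$ for $x\in K$, $d_K(x)\le0.7\Delta$ for $x\notin K$, and one of the following holds:
\begin{enumerate}[(I)]
\item $\partial K\le\Delta^{1.2}$ and $\gap(G[K])\ge\Delta^{0.27}$;
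\item $\partial K\le\Delta^{1.28}$ and $\gap(G[K])\ge\Delta^{0.9}$.
\end{enumerate}
Note that then $|K|\ge(1-o(1))\Delta$.
Take a maximal disjoint family of candidates of type (I), and extend it to a maximal disjoint family of candidates. Its members are the \emph{clusters}.

\begin{lemma}\label{lem:cover}
If $\Delta/2\le|Z|\le2.15\Delta$ and $\partial Z=O(\Delta^{1.19})$, then at most two clusters cover all but $o(\Delta)$ vertices of $Z$.
\end{lemma}

\begin{proof}
For a set $Y$ let $\hat Y=\{x:d_Y(x)\ge0.65\Delta\}$. Then $|Y\triangle\hat Y|=O(\partial Y/\Delta)$ and $\partial\hat Y=O(\partial Y)$.
If $\hat Z$ is not a candidate of type (I), then Lemma~\ref{lem:cheeger} splits it into $Y_1,Y_2$ with $e(Y_1,Y_2)=O(\Delta^{0.27}\min_i|Y_i|)$.
The minimum degree gives $|Y_i|\ge\Delta/2$. As $\partial Y_i=O(\Delta^{1.27})$, it follows that $(1-o(1))\Delta\le|Y_i|\le1.16\Delta$.
By Fiedler's bound, $\hat Y_1$ and $\hat Y_2$ are candidates of type (II).

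Every candidate $K'$ meets a cluster $K$, which can be taken of type (I) if $K'$ is.
The degrees of a common vertex show that $|K\cap K'|\ge0.2\Delta$.
Hence $|K'\setminus K|=O(\partial K/\gap(G[K']))=o(\Delta)$.
\end{proof}

A vertex of a cluster $K$ is \emph{light} if it has at most $\Delta^{0.29}$ neighbours outside $K$. All but $\Delta^{0.99}$ vertices of $K$ are light.
We distinguish three kinds of cluster.
\begin{itemize}
\item $K$ is \emph{large} if $|K|\ge(2+\gamma)\Delta$.
\item $K$ is \emph{tight} if it is not large and has a light vertex $v$ such that all but at most $\gamma\Delta$ neighbours of $v$ have codegree at most $\gamma\Delta$ with $v$.
\item $K$ is \emph{triangular} otherwise.
\end{itemize}

A tight cluster has $|K|\ge(2-2\gamma)\Delta$, and its \emph{sides} $K\cap N(v)$ and $K\setminus N(v)$ are joined by at least $(1-3\gamma)\Delta^2$ edges.
Hence all but $\Delta/100$ of its vertices are \emph{typical}, meaning that their neighbourhood differs from the opposite side in at most $\Delta/100$ vertices.
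By Lemma~\ref{lem:cheeger}, a tight cluster has $\gap(G[K])=\Omega(\Delta)$.

Let $P=\lceil\Delta^{0.03}\rceil$. In each tight or triangular cluster we fix $2P$ disjoint \emph{pairs} of light vertices.
In a tight cluster we take non-adjacent pairs of codegree at least $\Delta/2$.
In a triangular cluster we take non-adjacent pairs of codegree at least $\gamma\Delta$, if this is possible.

If it is not, then some set $U$ of $|K|-o(\Delta)$ light vertices contains no such pair. Fix $v\in U$.
Its codegrees with the vertices of $U$ sum to $(1-o(1))\Delta^2$, and its non-neighbours contribute at most $2.2\gamma\Delta^2+\Delta$.
So at least $0.6\Delta$ neighbours of $v$ in $U$ have codegree at least $(1-10\gamma)\Delta$ with $v$.
Any two of them have codegree at least $(1-20\gamma)\Delta$, so they form a clique $Q$. In particular $|Q\cap S|\le m$.
We choose the pairs inside $Q\setminus S$ and call them \emph{artificial}.

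From now on there are $p$ \emph{big} colours, the elements of $\ZZ_p$, and $m$ further \emph{small} colours, indexed by $[m]$.
Let $F\subseteq[k]\times[m]$. For $v\in V_i$ put $\delta_v=|\{c:(i,c)\in F\}|$, and write $\delta(K)=\sum_{v\in K}\delta_v$. Thus $\sum_v\delta_v=2\Delta|F|$.

The vertices of the artificial pairs in clusters with $\delta(K)\ge\Delta/2$ are called \emph{twins}. Let $\Sigma_F$ be the group generated by the transpositions of these pairs.
Form $G_F$ from $G$ by adding the images of all edges under $\Sigma_F$, and then deleting the edge inside each of these pairs.
The added edges are called \emph{new}. Each twin lies on $O(\gamma\Delta)$ of them.

For $v\in V_i$, the list $L_F(v)$ consists of all big colours and, unless $v$ is a twin, the small colours $c$ with $(i,c)\notin F$.
Our key lemma is the following.

\begin{lemma}\label{lem:key}
For every $F\subseteq[k]\times[m]$, we have $h(G_F,L_F)\le|F|$.
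\end{lemma}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

We play the game of Section~\ref{sec:partial} from $(G_F,L_F)$. Think of each vertex $v$ as holding a budget $\delta_v$, with one unit of cost priced at $2\Delta$.
In Steps 1--4 each cluster spends essentially its own budget to make the average of $\rho$ on it negative.
This causes a little damage outside the clusters, which Step 5 controls. Step 6 deals with the rest of the graph.

Put $\mu=\Delta^{0.36}$, $\Lambda=\lceil2000\mu\rceil$ and $\nu=\Delta^{0.38}$.
For a cluster $K$, write $\delta(K)=2\Delta j_K+\ell_K$ with integers $j_K\ge0$ and $0\le\ell_K<2\Delta$. Note that $j_K=O(M)$.
A tight cluster is \emph{isolated} if $\partial K<2\Lambda$.

Each vertex $x$ of a cluster $K$ has an \emph{account} $a_x$, which records the effect on $2d(x)-|L(x)|$ of the moves made in $K$.
It starts at $2\Delta-|L_F(x)|$, which is $\delta_x-1$ unless $x$ is a twin.
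It rises by $1$ whenever $x$ loses a colour by rejecting it or through the colouring of a $G$-neighbour in $K$. It falls by $2$ whenever a $G$-neighbour in $K$ is deleted.

Let $s_K$ be the sum of the accounts of the remaining vertices of $K$. The \emph{gain} of a sequence of moves is the decrease in $s_K$.
In Steps 1--4 only $O(M)$ vertices of each cluster are deleted, and always $|a_x|=O(M)$.

\subsection*{Step 1: free gains}
Suppose that $v\in K$, $c\in L(v)$, and no neighbour of $v$ outside $K$ has $c$.
A \emph{round at $(v,c)$} offers $c$, in some order, to the neighbours of $v$ that have it, until one accepts. If none does, it forces $v$.
Let $J$ be the set of vertices that reject. Up to an error $O(M)$, the gain is at least
\begin{equation}\label{eq:round}
d_K(u)-|J\setminus N_G(u)|\quad\text{if $u$ accepts},\qquad d_K(v)-|J|\quad\text{if $v$ is forced}.
\end{equation}

We treat the clusters in (A) and (B) below, one at a time.
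Every clear move is applied to the outside neighbours of a pair or of an isolated cluster, at most once for each, and it uses $O(\Lambda)$ colours.
So a pair or isolated cluster has lost only $O(\Lambda^2)=o(\Delta)$ colours when its turn comes. We can therefore clear using big colours that all its vertices still have.

\smallskip
\emph{(A) $K$ is triangular with $\delta(K)\ge\Delta/2$, or tight with $\ell_K\ge\Delta$ and $|K|\le2\Delta-\mu$.}
We repeat the following $P$ times. Take an intact pair $\{v,v'\}$, clear its neighbours outside $K$, and let $c$ be one of the deleted colours.
Play a round at $(v,c)$, offering $c$ first to the non-light vertices and then to the light ones in increasing order of codegree with $v$.
If $v$ is forced, play a round at $(v',c)$, again with the non-light vertices first.
Each repetition damages at most one other pair, so there are enough pairs.

By~\eqref{eq:round}, a repetition gains at least $\Delta/2$ if a non-light vertex accepts.
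In the other cases we have the following bounds, up to an error $O(\Delta^{0.29})$, or $O(\gamma\Delta)$ for artificial pairs.
If $v$ is forced, the gain is at least the codegree of the pair.
If $u$ accepts in the first round, the gain is at least $\max\{\Delta-|J|,|N_G(u)\cap N_G(v)|\}$.
By the choice of order, each repetition therefore gains at least
\begin{itemize}
\item $\gamma\Delta/3$ in a triangular cluster, and $\Delta/3$ if its pairs are artificial;
\item $(2\Delta-|K|)/2$ in a tight cluster, where any two light vertices have codegree at least $2\Delta-|K|-2\Delta^{0.29}$.
\end{itemize}

\smallskip
\emph{(B) $K$ is isolated, $\ell_K\ge\Delta$ and $|K|>2\Delta-\mu$.}
Call a vertex of $K$ \emph{interior} if it has no neighbour outside $K$. Call an edge $uv$ of $G[K]$ \emph{dominating} if $K\subseteq N(u)\cup N(v)$.
Let $\delta^*$ be the number of small colours that no interior vertex has.

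\begin{claim}\label{cl:isolated}
We can play so that one of the following holds.
\begin{enumerate}[(a)]
\item The gain is at least $\Delta/30$.
\item No clear move is made, the gain is at least $-O(M^2)$, and every vertex lies on fewer than $\Delta/10$ non-dominating edges. Moreover $a_x\le\delta^*-1$ for all remaining $x\in K$, and if $|K|<2\Delta$, then this inequality is strict for some vertex $z$.
\end{enumerate}
\end{claim}

\begin{proof}
Every $x\in K$ has $d_K(x)\ge\Delta-2\Lambda$. So by~\eqref{eq:round}, a round with at most $\Delta-b$ rejections gains at least $b-O(\Lambda)$.
If the vertex $v$ of a round is forced, we can follow with a round at a non-adjacent vertex that has the same colour and codegree at least $\Delta/3$ with $v$, and so obtain (a).
In each case below, a typical interior vertex of a suitable side will do. We may therefore assume that someone accepts.

Suppose first that some $v$ lies on at least $\Delta/10$ non-dominating edges. Clear all outside neighbours of $K$ to get a colour $c$. Play a round at $(v,c)$, taking the dominating edges first, and let $u$ accept.
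Then some vertex of $K$ still has $c$. This is clear if $uv$ is not dominating. Otherwise $u$ and $v$ have codegree at most $\mu$, so a later neighbour of $v$ keeps $c$.
Play a second round at such a vertex. As each vertex loses $c$ only once, the total gain is at least $3\Delta-|K|-O(\Lambda)$, giving (a).

Next, if an interior vertex has a small colour that at least $\Delta/20$ of its neighbours lack in $L_F$, one round gives (a).
Otherwise, consider a small colour held by an interior vertex. Passing to typical interior neighbours twice shows that it is missing from at most $\Delta/8$ of the lists $L_F(x)$, $x\in K$.

Take these $m-\delta^*$ colours, together with $e\le2$ big colours, so that their number is even and positive. We use them two at a time.
With the first, play a round at a typical interior vertex, aiming at acceptance by a typical interior vertex $u$ of the other side.
With the second, play a round at a typical interior vertex on the side of $u$, aiming at an interior vertex $u'$ such that $uu'$ is a dominating edge.
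If $|K|<2\Delta$, the first such $u,u'$ have a common neighbour $z$, and we exclude $z$ from all later targets.

In each round we make the offers to the at most $\Delta/4$ non-targets first, so that acceptance by one of them gives (a).
Acceptance by a target gains at least $-O(M)$.
If targets always accept, then each remaining vertex has lost at least $(m-\delta^*+e)/2$ neighbours and at most $e$ big colours. Hence
\[a_x\le2\Delta-(m-\delta^*+e)-(p-e)=\delta^*-1,\]
with strict inequality at $z$. This is (b).
\end{proof}

\subsection*{Step 2: delicate clusters}
The \emph{debt} $\kappa_y$ of a vertex $y$ is the number of colours it lost in clear moves, plus three times the number of twins in $N_G(y)$ that are not in the same cluster as $y$.
Its \emph{leak} $\lambda_y$ is initially equal to $\kappa_y$.
The \emph{load} of a cluster $K$ is $\sum_y\kappa_yd_K(y)/\Delta$. The loads sum to at most the total debt.

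A tight cluster is \emph{delicate} if $\ell_K>2\Delta-2\nu$, $|K|>2\Delta-\mu$, and it did not have outcome (a) in Claim~\ref{cl:isolated}.
For each delicate $K$ we choose a set $E_K$ of edges of $G$ leaving $K$. If $K$ is isolated, we take them all. Otherwise we take $\Lambda$ edges $xy$ with $x\in K$ and
\begin{equation}\label{eq:exit}
d_K(x)-d_K(y)\ge\Delta/4.
\end{equation}
This is possible because both ends of an edge violating~\eqref{eq:exit} lie on at least $\Delta/20$ edges of the cut. So there are at most $(20\,\partial K/\Delta)^2\le\partial K/2$ such edges.

\emph{Selecting} $K$ adds, for each edge of $E_K$, a debt of $2$ at both ends. If $K$ is not isolated, it also adds a leak of $0.0102$ at the outer end.
Let $D_0$ be the number of delicate clusters of load less than $1/4$. Pick each of them independently with probability $1/(100\Lambda)$.
Then drop those to which the other picked clusters would add a load of at least $1/4$.
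Taking expectations shows that we can select at least $D_0/(200\Lambda)$ clusters, each with load less than $1/2$ apart from its own contribution.
In particular, the vertices of a selected cluster have no debt from any other source.

We now finish with each selected isolated cluster $K$. It has outcome (b), so it has dominating edges and $|K|\le2\Delta$.
If $|K|=2\Delta$, then every vertex is interior, as it lies on a dominating edge; put $j=\delta^*$. Otherwise put $j=(\delta^*-1)^+$.
In both cases $j\le j_K$, because at least $2\Delta-\mu-2\Lambda$ vertices are interior.

Explode dominating edges between interior vertices other than $z$, until the cost reaches $j$ or no such edge is left.
In the second case all but $O(\Lambda)$ vertices of $K$ have degree at most $\Delta/9$, so the largest adjacency eigenvalue on $K$ is below $\Delta/2$.

In the first case, each unit of cost has deleted a $G$-neighbour of every vertex of $K$, and at most one colour. So $2d(x)-|L(x)|\le0$ throughout $K$.
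The inequality is strict everywhere if $|K|=2\Delta$. Otherwise it is strict at $z$ and at the ends of every deleted edge between remaining vertices, and hence somewhere in each component.

In either case, $E$ is negative definite on $K$ once the edges of $E_K$ are cut with parameter $1$.
We will make these cuts in the next step, and afterwards ignore $K$.

\subsection*{Step 3: the model}
Take the model of the current position given by Lemma~\ref{lem:spectral}, and cut all new edges with parameter $1$.
A new edge, whether cut or already deleted, has lowered $\sigma$ and raised $\rho$ by at most $2$ at each end.
Undo this effect at the twins by spreading twice the number of new edges at each twin.
This is allowed, since twins have $\sigma\ge(1-O(\gamma))\Delta$. It costs each neighbour of a twin at most $1$.

Outside the cluster of a twin, these effects are covered by the debts and leaks. Inside it, we add them to the accounts.
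This raises $s_K$ by $O(\gamma\Delta P)$, which is small compared with the gain $\Delta P/3$ from (A).

Next, for each selected $K$, cut the surviving edges $xy\in E_K$, where $x\in K$. Use parameter $1$ if $K$ is isolated and $0.99$ otherwise.
In the latter case $\rho_x$ falls by $0.01$ and $\rho_y$ rises by less than $0.0102$.
If $y$ has already been coloured, then $\rho_x$ has already fallen by at least $1$.
Let $n_x$ be the number of edges of $E_K$ at $x\in K$ if $K$ is selected, and $0$ otherwise.

The resulting model $(H,\sigma)$ has $H\subseteq G$ and satisfies
\begin{equation}\label{eq:book}
\sigma_x\ge\Delta-O(M)-\kappa_x,\qquad
\rho_x\le\begin{cases}a_x-0.01n_x+\lambda_x&\text{if $x$ is in a cluster,}\\ \delta_x-1+\lambda_x&\text{otherwise.}\end{cases}
\end{equation}
From now on we make only remove moves.

\subsection*{Step 4: spending the budgets of the clusters}
Let $j_K'=(j_K-1)^+$ if $K$ is a triangular cluster treated in (A). Let $j'_K=j_K+1$ if $K$ is delicate but not selected. Let $j_K'=j_K$ otherwise.
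In addition, increase $j_K'$ by $3$ if the load of $K$ is at least $\nu/4$.

Remove light vertices of $K$ until twice the number discarded plus the number coloured is at least $2j_K'$.
This costs at most $j_K'$ and preserves~\eqref{eq:book}. Writing $\beta_K\ge-O(M^2)$ for the net gain of Steps 1 and 3, we now have
\begin{equation}\label{eq:sK}
s_K\le\delta(K)-|K|-\beta_K-2\Delta j_K'+O(\Delta^{0.35}).
\end{equation}

We freeze the accounts at this point. Let $E_0$ be the present quadratic form, and let $H_K$ be the present graph on $K$.
It arises from $G[K]$ by deleting $O(M)$ vertices and a matching, so $\gap(H_K)\ge\gap(G[K])/2$.

\subsection*{Step 5: controlling the debts}
Let $\kappa_{\rm tot}$ be the total debt. First remove every vertex of debt at least $\Delta^{0.42}$.
Then, while some vertex has at least $\Delta^{0.42}$ neighbours in $H$ with positive debt, remove it.
If it is discarded, decrease the debt and the leak of each such neighbour by $1$, stopping at $0$.
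This step costs at most $\kappa_{\rm tot}/\Delta^{0.42}$.

Now every remaining $x$ has $\kappa_x\le\Delta^{0.42}$, and the debts of its remaining $G$-neighbours sum to $O(\Delta^{0.84})$.
Spread $\lambda$, and put $\pi=1.01A_H\lambda/\Delta\le1$. Set $\pi_x=0$ for deleted vertices.

In this model and all later ones we have $\rho\le O(M)$ and $\sigma\ge\Delta-O(M)-\kappa$.
Each deletion of a neighbour lowers $\rho$ by at least $1$, beyond what was used to decrease leaks. So every remaining $x\in K$ satisfies
\begin{equation}\label{eq:tilde}
\rho_x+|N_{H_K}(x)\setminus V(H)|\le\tilde\rho_x:=a_x+\pi_x-0.01n_x.
\end{equation}

We check that
\begin{equation}\label{eq:margin}
s_K+\sum_{x\in K}\pi_x-0.01\sum_{x\in K}n_x\frac{d_K(x)}{\Delta}\le\begin{cases}-\mu&\text{if $K$ is tight,}\\-\gamma\Delta/2&\text{otherwise.}\end{cases}
\end{equation}
Leave aside the three extra units of $j'_K$.
Then~\eqref{eq:sK} and Step 1 give $s_K\le-0.9\gamma\Delta$ if $K$ is not tight, and $s_K\le-\nu$ if $K$ is tight and not selected.
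The sum of $\pi$ over $K$ is at most $1.01$ times the load. It is also at most $|K|$, which the three extra units cover when the load is at least $\nu/4$.

If $K$ is selected, then $s_K\le2\mu$, and other clusters contribute at most $1$ to the sum of $\pi$.
By~\eqref{eq:exit}, each $xy\in E_K$ contributes at most $(0.0104\,d_K(y)-0.01\,d_K(x))/\Delta\le-0.002$ to the left side of~\eqref{eq:margin}.
These contributions total at most $-4\mu$, so~\eqref{eq:margin} holds.

\begin{claim}\label{cl:cap}
Let $g$ be a subsolution of this or a later model, with $g_v=1$. Then $v$ has fewer than $\Delta/5$ $H$-neighbours in each cluster.
\end{claim}

\begin{proof}
Suppose that $Z=N_H(v)\cap K$ has at least $\Delta/5$ vertices. The inequality at $v$ gives $\sum_{x\in Z}(1-g_x)\le\rho_v\le O(M)$.
Let $b_x=\Delta-d_K(x)$, and extend $g$ by zero. By~\eqref{eq:tilde}, every $x\in V(H_K)$ satisfies
\[\sum_{y\in N_{H_K}(x)}(g_x-g_y)-b_x(1-g_x)\le\tilde\rho_xg_x.\]
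Replace $g$ by the pointwise largest function $V(H_K)\to[0,1]$ satisfying these inequalities, and put $f=1-g$.
Then $\sum_Zf_x=O(M)$ still holds, and
\begin{equation}\label{eq:barrier}
\sum_{y\in N_{H_K}(x)}(f_x-f_y)+b_xf_x\ge-\tilde\rho_xg_x,\qquad\text{with equality where }f_x>0.
\end{equation}

Write $a=\gap(H_K)=O(\Delta)$, and note that $\|\tilde\rho\|=O(M\sqrt\Delta)$.
Multiplying~\eqref{eq:barrier} by $f_x$ and summing gives $\Lap_{H_K}(f)\le\|\tilde\rho\|\|f\|$.
As $f$ has average $O(M/\Delta)$ on $Z$, we also have $\|f\|^2=O(M^2/\Delta+\Lap_{H_K}(f)/a)$.
Hence $\|f\|=O(M\sqrt\Delta/a)$ and $\sum f_x=O(M\Delta/a)$.

The equality in~\eqref{eq:barrier} now gives $(\Delta-O(M))f_x\le O(M\Delta/a)+0.01n_x$. Therefore
\[\sum_xb_xf_x\le O(M\,\partial K/a)+0.01\sum_xn_x\frac{b_x}\Delta+o(1).\]
On the other hand, summing~\eqref{eq:barrier} gives $\sum b_xf_x\ge-\sum\tilde\rho_x-\|\tilde\rho\|\|f\|$.
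So the left side of~\eqref{eq:margin} is at least $-O(M(\partial K+M\Delta)/a)$.
This is $-O(\Delta^{0.34})$ for tight clusters and $-O(\Delta^{0.99})$ for all clusters, a contradiction.
\end{proof}

\subsection*{Step 6: the rest of the graph}
The pointwise maximum of two subsolutions is a subsolution, so there is a largest one, $g$. Put
\[\Psi=E(g)+0.95\|g\|^2\ge0,\qquad\alpha=\Delta^{-0.065}.\]
If $g=0$, then $h\le0$ and we stop. Otherwise $g_v=1$ for some $v$. We remove $v$ and repeat.

\begin{claim}\label{cl:greedy}
The value of $\Psi$ does not increase if $v$ is coloured. It falls by at least $(2-3\alpha)\Delta$ if $v$ is discarded.
\end{claim}

\begin{proof}
Let $g'$ be the new largest subsolution, extended by zero, and let $\Psi'$ be the new value.
Since $g'$ is also an old subsolution, $g'=\phi g$ for some $0\le\phi\le1$. We use the identity
\begin{equation}\label{eq:picone}
(\phi g)^{T}A_H(\phi g)=\sum_x\phi_x^2g_x(A_Hg)_x-\mathcal E,\qquad\mathcal E=\sum_{xy\in E(H)}g_xg_y(\phi_x-\phi_y)^2.
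\end{equation}
It gives $E(g')\le E(g)-\mathcal E$, which proves the first statement.

Suppose that $v$ is discarded. Put $N=N_H(v)$ and $D=g^2-g'^2$, extended by zero to $V(G)$.
The increase in $\sigma$ lowers $E(g')$ by $\sum_Ng_x'^2$, so
\[\Psi-\Psi'\ge\mathcal E+\sum_{x\in N}g_x'^2+0.95\sum_xD_x.\]
The edges at $v$ contribute at least $\sum_Ng_x'^2$ to $\mathcal E$. Also $\sum_Ng_x^2\ge\sigma_v^2/\Delta\ge\Delta-O(\Delta^{0.42})$.
If the claim fails, it follows that $\mathcal E=O(\Delta)$, $\sum D_x=O(\Delta)$, and
\begin{equation}\label{eq:fail}
2\sum_{x\in N}D_x-0.95\sum_xD_x\ge2\alpha\Delta.
\end{equation}
We will show that some level set of $D$ contradicts Claim~\ref{cl:cap}.

By Cauchy--Schwarz, $A_Hg^2\ge\sigma^2g^2/\Delta\ge(2\sigma-\Delta)g^2$.
Applying~\eqref{eq:picone} with $g^2$ and $1-\phi^2$ in place of $g$ and $\phi$, we get
\[\Lap_G(D)\le\Delta\|D\|^2-D^TA_HD\le2\sum_x(O(M)+\kappa_x)D_x^2+4\mathcal E.\]
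Average the inequality $D_y^2\le2D_x^2+2(D_x-D_y)^2$ over $x\in N_G(y)$.
With the bounds on debts from Step 5, this gives $\sum\kappa_yD_y^2\le o(\|D\|^2+\Lap_G(D))$.
Hence $\Lap_G(D)=O(M\Delta)$.

Let $Z_s=\{x:D_x>s\}$, and call $s\in(0,1)$ \emph{good} if $2|Z_s\cap N|-0.95|Z_s|\ge\alpha\Delta$.
By~\eqref{eq:fail}, the good values have measure at least $\alpha/2$. If $s_0$ is their infimum, then $|Z_{s_0}|\le2.11\Delta$.

Put $\xi=\alpha/100$. Call $x$ \emph{calm} if at least half of its $G$-neighbours $y$ have $|D_x-D_y|\le\xi$.
Only $O(M/\xi^2)=O(\Delta^{0.19})$ vertices are not calm.
Among the values above $s_0+\xi$ that $D$ takes on calm vertices, no five are pairwise more than $2\xi$ apart, as otherwise $|Z_{s_0}|\ge2.5\Delta$.
So some good $s$ has distance more than $\xi$ from the value at every calm vertex.

Each edge leaving $Z_s$ has an end that is not calm, or contributes at least $\xi^2$ to $\Lap_G(D)$. Thus $\partial Z_s=O(\Delta^{1.19})$.
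Since $|Z_s|\ge\alpha\Delta/2$, this forces $|Z_s|\ge(1-o(1))\Delta$, and so $|Z_s\cap N|\ge0.47\Delta$.
By Lemma~\ref{lem:cover}, some cluster contains at least $\Delta/5$ vertices of $N$, contradicting Claim~\ref{cl:cap}.
\end{proof}

\subsection*{The total cost}
Let $g$ and $\Psi$ be as at the start of Step 6. We have $E(g)=O(M\|g\|^2)$ and $\alpha M=o(1)$.
By Claim~\ref{cl:greedy}, the cost of Step 6, multiplied by $2\Delta$, is at most
\[(1+2\alpha)\Psi\le E(g)+0.96\|g\|^2\le E_0(g)+0.96\|g\|^2+O(\kappa_{\rm tot}).\]

Fix a cluster $K$, and take means, sums and norms over $V(H_K)$. Since $\gap(H_K)/M^2\to\infty$,
\[\sum(a_x-\bar a)g_x^2\le O(M)\|g\|\,\|g-\bar g\|\le\Lap_{H_K}(g)+o(\|g\|^2).\]
Together with~\eqref{eq:book}, this gives
\[E_0(g)+0.96\|g\|^2\le\sum_{x\text{ in no cluster}}\delta_x+\sum_K(s_K+0.97|K|)^++O(\kappa_{\rm tot}).\]

Charge each cluster with its term in this sum and with $2\Delta j_K'$. By~\eqref{eq:sK}, its charge is at most
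\[\max\{2\Delta j_K',\ \delta(K)-0.02\Delta\}.\]
A selected isolated cluster is charged only for its explosions, so at most $2\Delta j_K$.

Call a cluster \emph{active} if it was treated in (A), had outcome (a) in (B), or was selected.
Apart from the three extra units of $j_K'$, the charge is at most
\begin{itemize}
\item $\delta(K)-0.02\Delta$ if $K$ is active;
\item $\delta(K)+2\nu$ if $K$ is delicate but not selected;
\item $\delta(K)$ otherwise.
\end{itemize}

Let $t$ be the number of active clusters plus the sum of $|T|-1$ over all clear moves. Only active clusters create debts, and $\kappa_{\rm tot}=O(\Lambda t)$.
There are at most $4\kappa_{\rm tot}+D_0=O(\Lambda t)$ delicate clusters. At most $4\kappa_{\rm tot}/\nu$ clusters receive the three extra units.
Adding Step 5 and the non-positive costs of the clear moves, we find that $2\Delta$ times the total cost of any play is at most
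\[\sum_v\delta_v-0.02\Delta t+O(\Lambda t)\Big(\nu+\frac\Delta\nu+\Delta^{0.58}\Big)=2\Delta|F|-0.02\Delta t+O(\Delta^{0.98}t)\le2\Delta|F|.\]
Every play ends in a position with $h\le0$, so Lemma~\ref{lem:key} follows.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=|V(G)|=k(m+p-1)$.
For $F\subseteq[k]\times[m]$, let $C_F$ be the subcomplex of $\Sigma_F$-invariant chains in $C(G_F,L_F)$.
As $p$ is odd, it is a direct summand. So Lemma~\ref{lem:key} gives
\begin{equation}\label{eq:acyclic}
H_j(C_F)=0\qquad\text{for }j<n-|F|.
\end{equation}

If a face gives the two twins of a pair the same colour, then their transposition reverses its orientation. Such a face does not occur in an invariant chain.
Thus every chain in $C_F$ is supported on proper partial colourings of $G$ itself.
Moreover, $C_{F'}\subseteq C_F$ whenever $F\subseteq F'$, and $\ZZ_p$ acts on each $C_F$ by translating the big colours.

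Let $\Theta$ be the complex whose vertices are the pairs $(i,c)$, with $i\in[k]$ and $c$ a colour, and whose faces are the sets containing at most $p-1$ big colours for each $i$.
For a face $\tau$, let $F(\tau)=([k]\times[m])\setminus\tau$. Note that $|\tau|\le n-|F(\tau)|$.
We construct, by induction on $|\tau|$, an equivariant chain map $\Phi$ on $\Theta$ with $\Phi(\tau)\in C_{F(\tau)}$.

If $\tau$ has only small colours, let $\Phi(\tau)$ be the corresponding part of the colouring $\varphi$ from Section~\ref{sec:few}. It lies in $C_{F(\tau)}$ because $S$ contains no twins.
The other faces are permuted freely by $\ZZ_p$.
For one face $\tau$ in each orbit, $\Phi(\partial\tau)$ is a cycle of $C_{F(\tau)}$, and hence a boundary by~\eqref{eq:acyclic}.
Let $\Phi(\tau)$ be a chain that it bounds, and extend equivariantly.

Compose $\Phi$ with the projection $(v,c)\mapsto(i,c)$, for $v\in V_i$, and factor out all faces that do not contain $[k]\times[m]$.
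A class that receives all $m$ small colours receives at most $p-1$ big ones.
So we obtain an equivariant chain map $\psi:R\to R$, where $R$ is spanned by the faces of $\Theta$ containing $[k]\times[m]$. By construction, $\psi$ is the identity on $R_{km}=\FF_p$.

Up to a shift of degree, $R$ is the augmented chain complex of a sphere, namely the join of $k$ boundaries of $(p-1)$-simplices. We therefore have an exact sequence
\[0\to H_n(R)\to R_n\to\dots\to R_{km+1}\to R_{km}\to0,\]
in which $H_n(R)\cong\FF_p$ and $R_{km+1},\dots,R_n$ are free $\FF_p[\ZZ_p]$-modules.
The connecting maps give a natural isomorphism from the non-zero group $H^1(\ZZ_p;R_{km})$ to $H^{1+k(p-1)}(\ZZ_p;H_n(R))$.
Hence $\psi$ is non-zero on $H_n(R)$.

The fundamental cycle of the sphere involves every facet, so every facet is the projection of a proper colouring of $G$.
Take the facet that omits the big colour $0$ from every class.
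The corresponding colouring uses each of the other $2\Delta$ colours exactly once in every class. Its colour classes are the required independent transversals.
\end{proof}

\end{document}
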